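\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}

\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CF}{\mathit{CF}}
\newcommand{\HF}{\mathit{HF}}
\newcommand{\HH}{\mathit{HH}}
\newcommand{\CFa}{\widehat{\CF}}
\newcommand{\HFa}{\widehat{\HF}}
\newcommand{\CFDa}{\widehat{\mathit{CFD}}}
\newcommand{\CFDDa}{\widehat{\mathit{CFDD}}}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\bT}{\mathbf T}
\newcommand{\bD}{\mathbf D}
\newcommand{\bd}{\boldsymbol\delta}
\newcommand{\als}{\boldsymbol\alpha}
\newcommand{\bes}{\boldsymbol\beta}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Mor}{Mor}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\thick}{thick}

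\newtheorem{introthm}{Theorem}
\numberwithin{equation}{section}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\begin{document}
\title{Computing $\HF^-$ by factoring mapping classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Lipshitz, Ozsv\'ath and Thurston compute $\HFa$ of a closed three-manifold from a factorization of a Heegaard gluing map into arc-slides. We extend their algorithm, in every genus, to the full Heegaard Floer complex over $\F_2[[U]]$. To a surface we associate a curved deformation of the tensor algebra on the boundary Dehn twist bimodule. The bordered invariant of a handlebody lifts to this algebra without acquiring new generators, and the morphisms between two lifts compute $\HF^-$. Both the algebra and the lifts are found by solving linear equations.
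\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Heegaard Floer complex $\CF^-(Y)$ of a closed, oriented three-manifold is a free complex over $\F[U]$ \cite{OS04a}; throughout, $\F=\Z/2$. Its specialization at $U=0$ has homology $\HFa(Y)$. Lipshitz, Ozsv\'ath and Thurston \cite{LOT14} showed how to calculate this specialization with bordered Floer homology. One cuts $Y$ into two handlebodies, writes the gluing map as a product of arc-slides, and composes explicit bimodules, one for each factor. These bimodules count only curves which miss the basepoint, so the action of $U$ is absent from the answer.

The aim of this paper is to recover it. We show that the modules produced by their algorithm can be extended, by linear algebra alone, to modules which compute $\CF^-(Y)/U^\ell$ for any given $\ell$. This determines $\HF^+(Y)$ and the $U$-completed groups $\HF^-(Y)$ and $\HF^\infty(Y)$, with their module structures, $\mathrm{spin}^c$ decompositions and relative gradings.

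There are several earlier ways to go beyond $U=0$. The nice diagrams of Sarkar and Wang \cite{SW} were adapted to small truncations by Ozsv\'ath, Stipsicz and Szab\'o \cite{OSS}. Manolescu, Ozsv\'ath and Thurston \cite{MOT} proved that the full theory is computable, using grid diagrams and the link surgery formula \cite{MO}. Bordered versions of $\HF^-$ have been developed for torus boundary, by Lipshitz, Ozsv\'ath and Thurston \cite{LOT21,LOT23} and by Zemke \cite{Zem}. To our knowledge, Theorem~\ref{thm:main} below is the first formula for $\HF^-$ in terms of bordered invariants of the two sides of a Heegaard surface of arbitrary genus.

We now describe the ingredients of the formula.

\subsection{The algebra associated to a surface}

Let $F$ be the surface of genus $g$ given by the split pointed matched circle. Since Heegaard splittings can be stabilized, we assume in this introduction that $g\ge2$. Let $A$ be the central ($g$-strand) summand of the strands algebra over which $\CFDa(H)$ is defined, for $\partial H=F$. It is graded by a Heisenberg group $G$ with central element $\lambda$. Our grading conventions are in Section~\ref{sec:gradings}.

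The algebra $A$ has a finite-dimensional resolution by projective bimodules \cite{LOT11}. Dualizing it gives a finite-dimensional projective model for
\[
Q=\RHom_{A\otimes A^{\mathrm{op}}}(A,A\otimes_\F A)[g].
\]
This is the bimodule of a boundary Dehn twist, with a particular grading.

\begin{proposition}\label{prop:sigma}
Up to homotopy, there is exactly one non-zero $A_\infty$ bimodule morphism $\sigma\colon A\to Q$ of degree zero which induces the zero morphism on $\CFDa$ of the $0$-framed handlebody.
\end{proposition}

Let $T_m=Q^{\otimes_A m}[-2m]$, so that $T_0=A$. Elements of $T_m$ are said to have \emph{weight} $m$. The weight will play the part of the exponent of $U$.

\begin{definition}
A \emph{minus algebra of depth $\ell$} is the space $\bT=\bigoplus_{m<\ell}T_m$, together with a graded, strictly unital, curved $A_\infty$ structure $\mu=\sum_{j\ge0}\mu^{(j)}$ such that:
\begin{enumerate}
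\item $\mu^{(j)}$ raises the total weight by $j$;
\item $\mu^{(0)}$ consists of the differential and product of the tensor algebra;
\item the restriction of $\mu^{(1)}$ to inputs from $A$ is a Hochschild cocycle representing $\sigma$.
\end{enumerate}
\end{definition}

\begin{introthm}\label{thm:algebra}
For every $g\ge2$ and $\ell\ge1$ there is a minus algebra of depth $\ell$. It has finitely many non-zero operations, and these can be found by solving a finite sequence of finite linear systems over $\F$.
\end{introthm}

\subsection{Lifting the module of a handlebody}

By a \emph{handlebody module} we mean a finitely generated, graded type $D$ structure $D=(X,\delta)$ which is graded homotopy equivalent to $\CFDa(H)$ for a bordered handlebody $H$. Theorem~3 and Section~7 of \cite{LOT14} produce such a module from a factorization of the boundary parametrization into arc-slides.

\begin{definition}
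A \emph{lift} $\bD$ of $D$ to a minus algebra $\bT$ is a map $\bd\colon X\to\bT\otimes X$ of degree $\lambda^{-1}$, linear over the idempotents, whose weight-zero part is $\delta$ and which satisfies
\begin{equation}\label{eq:MC}
\sum_{k\ge0}\mu_k(\bd,\dots,\bd)=0 .
\end{equation}
Here $\mu_k$ is extended to matrices with entries in $\bT$.
\end{definition}

\begin{introthm}\label{thm:lift}
Every handlebody module lifts to every minus algebra. A lift is found by solving one linear system in each weight.
\end{introthm}

\subsection{Calculating $\HF^-$ from a Heegaard splitting}

Given two lifts, let $\Mor_\bT(\bD_1,\bD_2)$ be the space of maps $X_1\to\bT\otimes X_2$ linear over the idempotents, with differential
\[
\partial f=\sum_{i,j\ge0}\mu_{i+j+1}(\underbrace{\bd_1,\dots,\bd_1}_{i},f,\underbrace{\bd_2,\dots,\bd_2}_{j}).
\]
This is a perturbation of the finite-dimensional complex $\bigoplus_{m<\ell}\Mor_A(D_1,T_m\otimes_A D_2)$, and it is filtered by weight.

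\begin{introthm}\label{thm:main}
Let $Y=-H_1\cup_F H_2$ be a Heegaard splitting of genus $g\ge2$. Let $\bT$ be any minus algebra of depth $\ell$, and let $\bD_i$ be any lift of a handlebody module $D_i$ for $H_i$. Then there is a homotopy equivalence of filtered complexes over $\F$
\[
\CF^-(Y)/U^\ell\;\simeq\;\Mor_\bT(\bD_1,\bD_2),
\]
where the left side is filtered by powers of $U$. It respects the decomposition into $\mathrm{spin}^c$ structures and the relative Maslov gradings.
\end{introthm}

The case $\ell=1$ is the morphism form of the main theorem of \cite{LOT14}. The filtration is enough to recover the module structure:

\begin{corollary}\label{cor:algorithm}
From a factorization of the gluing map into $n$ arc-slides, Theorems~\ref{thm:algebra}--\ref{thm:main} compute, in finite time, the relatively graded homotopy type over $\F[[U]]$ of the completion of $\CF^-(Y,\mathfrak s)$, for every $\mathfrak s$. For fixed $g$ and $\ell$, the homotopy type of $\CF^-(Y)/U^\ell$ is obtained in time polynomial in the sizes of $D_1$ and $D_2$, and hence in time $2^{O(n)}$.
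\end{corollary}

\subsection{Organization}

Section~\ref{sec:prelim} collects the facts we need from bordered Floer theory. In Section~\ref{sec:twist} we find $\sigma$ in a surgery triangle, and in Section~\ref{sec:gen} we show that its cone is generated by handlebodies. Section~\ref{sec:def} contains the obstruction theory, including the proofs of Theorems~\ref{thm:algebra} and~\ref{thm:lift}. In Section~\ref{sec:cat} we regard $\CF^-$ as a deformation of a category of handlebodies. We show that the Hochschild cohomology of this category vanishes in the negative degrees which govern the coefficients of $U^2,U^3,\dots$, and we identify the coefficient of $U$. Section~\ref{sec:assemble} deduces Theorem~\ref{thm:main}.

\subsection{Further remarks}

Several ideas are borrowed. Treating the addition of a divisor as a deformation, to be identified through Hochschild cohomology, is Seidel's strategy \cite{Sei02}. So is encoding the divisor by a natural transformation from the Serre functor to the identity \cite{Sei14}, and so is deducing generation from a relation among Dehn twists \cite[Section~5]{Sei08}. Auroux \cite{Aur} interpreted bordered Floer homology in terms of Fukaya categories of symmetric products. Generation by handlebodies under surgery triangles was studied by Baldwin and Bloom and by Culler; see \cite{Cul}. The tensor algebra on $Q[-2]$ is one of Keller's Calabi--Yau completions \cite{Kel}. For the torus, a uniqueness theorem for deformations characterizes the algebra of \cite{LOT21}, and curved extensions of $\CFDa$ appear in \cite{HRW}.

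We do not treat integer coefficients or absolute gradings. We also do not give a closed formula for the operations $\mu^{(j)}$.

\section{Preliminaries}\label{sec:prelim}

After fixing conventions, we list the results we quote and draw three consequences from them. Unless stated otherwise, the genus in Sections~\ref{sec:prelim}--\ref{sec:gen} is any $g\ge1$.

\subsection{Gradings and morphisms}\label{sec:gradings}

We use the refined grading group $G$, a central extension of $H_1(F)$ by $\langle\lambda\rangle\cong\Z$ whose commutator pairing is twice the intersection form. Differentials have degree $\lambda^{-1}$, the variable $U$ has degree $\lambda^{-2}$, and the shift $[1]$ multiplies degrees by $\lambda$.

A \emph{graded bimodule} is graded by $G$ itself, with both actions homogeneous. A handlebody module is graded by $G/L$, where the subgroup $L$ comes from periodic domains and projects isomorphically onto $\ker(H_1(F)\to H_1(H))$. Morphisms between two such modules are graded by $L_1\backslash G/L_2$. This grading records $\mathrm{spin}^c$ structures and relative Maslov gradings.

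We write $\Hom$ for all morphisms in the derived category, gradings being forgotten, and $\Hom^j$ for those of degree $\lambda^{-j}$. Other upper indices are cohomological in the same sense. For graded bimodules, $\Hom$ is graded by $H_1(F)$, and its part of degree $0\in H_1(F)$ is $\bigoplus_j\Hom^j$. Tensor products of modules and bimodules are derived. For a bimodule morphism $f$ and a module $X$, put $f_X=f\otimes1_X$.

Finally, $\thick(\,\cdot\,)$ denotes closure under cones, direct summands and isomorphisms in the ungraded derived category. The modules and bimodules over $A$ that we use are perfect. They have finite-dimensional $\Hom$ spaces, so the Krull--Schmidt theorem applies.

\subsection{Results from bordered Floer theory}

\begin{enumerate}
\item[(B1)] Gluing bordered manifolds corresponds to tensor product, compatibly with gradings. Mapping classes give invertible bimodules, and the identity gives $A$ \cite{LOT18,LOT15}. The bimodule of a mapping class acting trivially on $H_1(F)$ is graded by $G$ \cite[Section~6.2]{LOT14}.

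\item[(B2)] $\Mor(\CFDa(Y_1),\CFDa(Y_2))\simeq\CFa(-Y_1\cup Y_2)$ \cite[Theorem~1]{LOT11}.

\item[(B3)] The diagonal bimodule $A$ is perfect. The Serre bimodule $S=\Hom_\F(A,\F)$ is the bimodule of a boundary Dehn twist \cite[Theorem~10 and Section~5]{LOT11}. Its inverse is $Q[-g]$.

\item[(B4)] The Hochschild homology of the bimodule of a mapping class is the hat knot Floer homology of the binding of the corresponding open book \cite{LOT15}.

\item[(B5)] Given bordered curves $\als$ and sets of attaching circles $\bes^0,\dots,\bes^k$ forming a provincially admissible diagram, polygon counts define maps
\[
\Psi_k\colon\CFa(\bes^0,\bes^1)\otimes\dots\otimes\CFa(\bes^{k-1},\bes^k)\to\Mor(\CFDa(\als,\bes^0),\CFDa(\als,\bes^k))
\]
satisfying the relations of an $A_\infty$ functor. Under gluing, $\Psi_1$ becomes the triangle map of the glued diagram, up to homotopy. The same holds for bimodules \cite[Sections~4--5]{LOT16}.

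\item[(B6)] Let $c$ be a simple closed curve in the punctured surface $F^\circ$. Let $N_c$ be the bimodule of the surface-framed surgery on $c\times\{\frac12\}\subset F\times[0,1]$. There is an ungraded exact triangle $\tau_c\to A\to N_c\to\tau_c$, where $\tau_c$ is the bimodule of a Dehn twist about $c$ whose handedness is independent of $c$. The middle map is $\Psi_1(\Theta)$, for $\Theta$ the top generator in a triple diagram for the surgery. This is the surgery triangle of \cite[Section~4]{OS05} in its bordered form; see \cite[Section~11.2]{LOT18} and \cite[Section~5]{LOT16}.
\end{enumerate}

We put $P=Q^{-1}=S[-g]$.

\begin{lemma}\label{lem:HH}
We have $\Hom^j(A,A)=0$ for $j<0$, and $\Hom^0(A,A)=\F$. The minimal idempotents form a basis of $\HH_*(A)$, and $\Hom(A,P)=\Hom^g(A,P)$ is dual to $\HH_*(A)$.
\end{lemma}

\begin{proof}
Tensoring with $\CFDDa(\mathbb I)$ is an equivalence, so we may compute $\Hom^j(A,A)$ from the endomorphism complex of $\CFDDa(\mathbb I)$. By \cite[Section~3]{LOT14}, the part of this complex in degrees $\lambda^{-j}$ is the diagonal subalgebra, and each of its basic elements is a product of chord-like elements. These occur in the differential of $\CFDDa(\mathbb I)$, so they have degree $\lambda^{-1}$. Thus the complex vanishes for $j<0$ and is spanned by idempotents for $j=0$. Any two minimal idempotents are joined by a chain of chords, so the identity is the only non-zero cycle of degree zero.

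The binding of the open book with trivial monodromy is the Borromean knot, whose knot Floer homology has dimension $2^{2g}$ \cite[Section~9]{OS04b}. This equals the number of minimal idempotents in the whole strands algebra. Their classes in Hochschild homology are independent, because the augmentation splits their inclusion. By (B4) they form a basis. Finally, $\Hom(A,S)=\HH_*(A)^*$ by adjunction.
\end{proof}

\begin{lemma}\label{lem:regrade}
Two graded invertible bimodules which are isomorphic as ungraded bimodules are isomorphic up to a shift.
\end{lemma}

\begin{proof}
It is enough to consider an ungraded isomorphism $\phi\colon A\to K$. Let $J\subset H_*(A)$ be the nilpotent ideal of classes with non-zero support. The quotient $H_*(K)/JH_*(K)$ has one generator $x_i$ for each minimal idempotent $i$; let $h_i\in G$ be its degree.

For a chord $\rho=i\rho j$ of length one, $\rho x_j=x_i\rho\ne0$ modulo $J^2H_*(K)$. Hence $\gr(\rho)h_j=h_i\gr(\rho)$. Chains of such chords connect all the idempotents, and closed chains realize all of $H_1(F)$; compare \cite[Section~4.3]{LOT14}. So the $h_i$ all equal a single central element $\lambda^e$. The component of $\phi$ of degree $\lambda^e$ is then onto modulo $J$. By Nakayama's lemma and a dimension count, it is an isomorphism on homology.
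\end{proof}

\begin{lemma}\label{lem:handlebody}
If $M$ is a handlebody module, then $\Hom(M,M)$ is an exterior algebra on $g$ elements of $\Hom^1(M,M)$, and $P\otimes M\cong M$ as graded modules.
\end{lemma}

\begin{proof}
By (B1), it suffices to prove the first claim for the $0$-framed handlebody. Its module has a single generator $x$, with $\delta x=\sum_{i=1}^g a(\xi_i)x$ for disjoint chords $\xi_i$ \cite[Section~1.4]{LOT14}. The endomorphisms whose degree is a power of $\lambda$ are spanned by the products of the $a(\xi_i)$, and their differentials vanish. By (B2) these $2^g$ classes account for all the homology.

A boundary twist does not change a bordered manifold with connected boundary. The normalizer of $L$ is $L\times\langle\lambda\rangle$, so (B3) and Lemma~\ref{lem:regrade} give $S\otimes M\cong M[e]$ for some $e$. Serre duality then reads $\Hom^j(M,M)^*\cong\Hom^{e-j}(M,M)$, which forces $e=g$.
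\end{proof}

\subsection{Gradings of polygons}\label{sec:polygons}

The maps in \cite{LOT16} are ungraded, so we record their behavior with respect to gradings. Let $B$ be a class of polygons with one side on $\als$ and with $n_z(B)=0$, and let $\vec\rho$ be a compatible sequence of chords. Let $\operatorname{ind}(B,\vec\rho)$ be the index for a fixed conformal structure. It is the sum of Sarkar's expression in $B$ \cite{Sar} and of the same function of $\vec\rho$ as for bigons \cite[Section~4]{LOT16}. Therefore, as for bigons, there is an element $\gamma(B)\in G$ such that the algebra element attached to $\vec\rho$, if non-zero, has degree $\gamma(B)\lambda^{-\operatorname{ind}(B,\vec\rho)}$.

Sarkar's proof that his expression is additive is a computation with intersection numbers, valid for arbitrary classes. On a bordered surface its only new term comes from the ends of the $\alpha$-arcs. This is the linking term which defines the product in $G$, exactly as in \cite[Chapter~10]{LOT18}. Consequently
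\begin{equation}\label{eq:additive}
\gamma(B_1*B_2)=\gamma(B_1)\gamma(B_2),\qquad\gamma(\varphi*B)=\lambda^{\operatorname{ind}\varphi}\gamma(B),
\end{equation}
where $\varphi$ is a class with no side on $\als$ and with $n_z(\varphi)=0$. The same holds with two boundary components.

\section{The boundary Dehn twist}\label{sec:twist}

Let $N=N_c$, where $c$ is parallel to $\partial F^\circ$. Thus $N$ is the bimodule of $0$-surgery on a meridian of the framed arc in $F\times[0,1]$. In this section we grade the corresponding triangle (B6) and use it to prove Proposition~\ref{prop:sigma}.

\begin{proposition}\label{prop:triangle}
The bimodule $N$ is graded, and there is an exact triangle of graded bimodules and degree-zero maps
\begin{equation}\label{eq:triangle}
P\xrightarrow{\,s\,}A\xrightarrow{\,u\,}N\xrightarrow{\,v\,}P[1].
\end{equation}
Moreover:
\begin{enumerate}
\item $s_M=0$ for every handlebody module $M$, so $u_M$ is split injective;
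\item $P\otimes N\cong N\cong N\otimes P$ as graded bimodules;
\item $s\ne0$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{The diagram.} Start from the standard genus $2g$ diagram for the identity map, with circles $\beta_1,\dots,\beta_{2g}$ and arc $\mathbf z$. Add a circle $\alpha_0$ separating the left $\alpha$-arcs from the right ones, and a circle $\beta_0$ parallel to the left boundary. Each crosses $\mathbf z$ once. Attach a handle with feet near the two ends of $\mathbf z$, and reroute $\mathbf z$ over it so as to miss $\alpha_0$ and $\beta_0$. Let $\beta_\infty$ follow the old arc and return over the handle.

The curves $\bes=\{\beta_\infty,\beta_1,\dots,\beta_{2g}\}$ give a stabilization of the identity diagram. In it, $\beta_0$ is a $0$-framed meridian of the framed arc, and it meets $\beta_\infty$ once. So $N$ is given by $\bes'=\{\beta_0,\beta_1',\dots,\beta_{2g}'\}$, where primes denote small translates.

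The provincial periodic domains of $(\als,\bes')$ are the multiples of the genus $g$ region $\Pi$ between $\beta_0$ and $\alpha_0$. Its Euler measure is $-2g$. A generator $\mathbf y$ in the central summand occupies $g$ left arcs. It therefore has one point on $\beta_0$, one on $\alpha_0$, and $g-1$ inside $\Pi$. Thus
\[
\operatorname{ind}\Pi=e(\Pi)+2n_{\mathbf y}(\Pi)=-2g+2g=0.
\]
To achieve admissibility, push a finger of $\beta_0$ across $\alpha_0$, alongside the old arc. No curve of $(\als,\bes')$ runs over the new handle, and the first homology modulo these curves and the boundary is generated by $\beta_\infty$. So all generators lie in one $\mathrm{spin}^c$ structure, and $\Pi$ has index zero at each of them.

\emph{The grading.} Every generator $\mathbf y$ of $(\als,\bes')$ is joined to a generator of $(\als,\bes)$ by a triangle class through $\Theta$. Give $\mathbf y$ the degree in $G$ for which this class is homogeneous of degree zero. Any triply periodic domain is the sum of a periodic domain for $(\als,\bes)$, a multiple of $\Pi$, and thin domains between $\beta_i$ and $\beta_i'$. The last two kinds are provincial and have index zero. By \eqref{eq:additive}, the degree of $\mathbf y$ is well defined, it identifies the grading set of $N$ with $G$, and $u=\Psi_1(\Theta)$ has degree zero.

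\emph{The third term.} Complete $u$ to a graded triangle $P'\xrightarrow{s}A\to N\to P'[1]$. By (B3), (B6) and Lemma~\ref{lem:regrade}, $P'$ is a shift of $P$ or of $P^{-1}$.

Let $M=\CFDa(H)$. Then $N\otimes M=\CFDa(H\#(S^1\times S^2))$ consists of two copies of $M$ in adjacent degrees. Applying $\Hom(M,-)$ to the triangle and counting dimensions gives $s_M=0$. Hence $N\otimes M\cong M\oplus(P'\otimes M)[1]$. If we complete $H$ to $S^3$, then by (B5) $u$ becomes the two-handle map $\HFa(S^3)\to\HFa(S^1\times S^2)$. This map has degree $-\frac12$, so its image is the lower generator \cite{OS03}. It follows that $N\otimes M\cong M\oplus M[1]$ and $P'\otimes M\cong M$. By Lemma~\ref{lem:handlebody}, $P'\cong P^{\pm1}$.

A boundary twist is $\pm1$-surgery on a parallel copy of $c$. After $0$-surgery on $c$, this copy bounds a disk which misses the framed arc. So $P'\otimes N$ and $N\otimes P'$ are shifts of $N$, and tensoring with $M$ shows that the shifts vanish.

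Suppose that $s=0$. Then $A\oplus P'[1]\cong N\cong P'\oplus(P'\otimes P')[1]$, so $A$ is isomorphic to $P'$ or to $(P'\otimes P')[1]$. The first contradicts $\Hom^0(A,P)=0$, and the second contradicts $M\not\cong M[1]$. Hence $s\ne0$. Since $\Hom^0(P^{-1},A)=\Hom^0(A,P)=0$, we conclude that $P'\cong P$.
\end{proof}

Define $\sigma\colon A\to Q$ by $s=1_P\otimes\sigma$. Its cone is $Q\otimes N\cong N$, and $\sigma_M=0$ for every handlebody module $M$.

\begin{lemma}\label{lem:vanish}
Let $g\ge2$. Then $\Hom^0(A,N)=\F\cdot u$. For $j<0$ and $m\ge0$,
\[
\Hom^j(A,N)=0=\Hom^j(A,Q^{\otimes m}).
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:HH}, $\Hom^j(A,P)=0$ for $j\le1$. So \eqref{eq:triangle} gives $\Hom^j(A,N)\cong\Hom^j(A,A)$ for $j\le0$. The last claim follows by induction from the triangles $Q^{\otimes(m-1)}\to Q^{\otimes m}\to N$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:sigma}]
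The morphism $\sigma$ has the required properties. Suppose $f\in\Hom^0(A,Q)$ has $f_M=0$. Its image in $\Hom^0(A,N)=\F\cdot u$ also vanishes on $M$, and so is zero because $u_M\ne0$. Hence $f$ lies in $\sigma\circ\Hom^0(A,A)=\F\cdot\sigma$.
\end{proof}

\begin{corollary}\label{cor:central}
For $g\ge2$ we have $1_Q\otimes\sigma=\sigma\otimes1_Q$ in $\Hom^0(Q,Q\otimes Q)$.
\end{corollary}

\begin{proof}
As $Q$ is invertible, $1_Q\otimes\sigma=\sigma'\otimes1_Q$ for a non-zero $\sigma'\in\Hom^0(A,Q)$. This $\sigma'$ vanishes on $Q\otimes M\cong M$, so it equals $\sigma$.
\end{proof}

\section{Generation by handlebodies}\label{sec:gen}

We next show that the cone of $\sigma$ can be built from handlebodies. This is what will allow us to transfer Lemma~\ref{lem:vanish} to a category on which $\CF^-$ is defined.

\begin{proposition}\label{prop:generate}
There are handlebody modules $M_1,\dots,M_r$ such that $N$, viewed as a left module, lies in $\thick(M_1,\dots,M_r)$.
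\end{proposition}

Write $N=\bigoplus_aN_a$ as a sum of indecomposable graded bimodules. A finite-dimensional $\Z$-graded algebra is local if its degree-zero part is \cite{GG}. Applying this repeatedly to the gradings of Section~\ref{sec:gradings}, we see that each $N_a$ is also indecomposable as an ungraded bimodule.

\begin{lemma}\label{lem:detect}
For each $a$ there is a handlebody module $M$ with $N_a\otimes M\ne0$.
\end{lemma}

\begin{proof}
Suppose not. Let $e\in\Hom^0(N,N)$ be the projection to $N_a$, and put $w=v\circ e\circ u\in\Hom^1(A,P)$. If $g\ge2$, then $w=0$ by Lemma~\ref{lem:HH}.

If $g=1$, then $w\in\Hom(A,S)$ is a functional on $\HH_*(A)$. Its value on the Chern character of a module $X$ is the Serre trace of $w_X$, and $w_X=0$ for every solid torus. The Chern character of a type $D$ structure is the sum of the idempotents of its generators. For each of the two idempotents there is a solid torus with a single generator, lying in that idempotent. So again $w=0$.

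By exactness, $e\circ u$ is a scalar multiple of $u$. The scalar is zero, because $e_M=0$ and $u_M\ne0$. Hence $N_a$ is a summand of the cone $P[1]$ of $u$. This is impossible, since $P$ is indecomposable and $P\otimes M\ne0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:generate}]
We forget gradings and use induction on $g$. Fix $a$, and choose $M=\CFDa(H)$ as in Lemma~\ref{lem:detect}. Then $N_a\otimes M$ is a non-zero summand of $M\oplus M$, and hence a sum of copies of $M$.

The chain relation writes a boundary twist as a product $\tau=\tau_{c_1}\otimes\dots\otimes\tau_{c_k}$ of twists about non-separating curves. After conjugating, we may assume that $c_k$ bounds a disk in $H$. Compose the maps of (B6) to obtain
\[
f\colon\tau\to\tau_{c_2}\otimes\dots\otimes\tau_{c_k}\to\dots\to\tau_{c_k}\to A .
\]
We have $\tau_{c_k}\otimes M\cong M$ and $N_{c_k}\otimes M\cong M\oplus M$. The dimension count used for $s_M$ therefore shows that the last map vanishes on $M$. So $f_M=0$.

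By Proposition~\ref{prop:triangle}, each $\tau^{j}\otimes N_a$ is isomorphic to an indecomposable summand of $N$. The map $f\otimes1\colon\tau^{j+1}\otimes N_a\to\tau^j\otimes N_a$ is not an isomorphism, because tensoring with $M$ turns it into the zero map between non-zero modules. The radical of $\Hom(N,N)$ is nilpotent, so the composite $\tau^m\otimes N_a\to N_a$ is zero for large $m$. Thus $N_a$ is a summand of its cone. That cone is an iterated extension of bimodules $N_{c_i}\otimes\phi\otimes N_a$, with $\phi$ the bimodule of a mapping class.

It remains to treat $N_{c_i}\otimes\phi\otimes N$. Since $c_i$ is non-separating, $N_{c_i}=V\otimes V'$, where $V'$ and $V$ are the bimodules of elementary cobordisms to and from genus $g-1$. Tensoring with $V$ takes handlebody modules to handlebody modules. If $g=1$, the intermediate algebra is $\F$, and our left module is a sum of copies of the solid torus module $V$. If $g>1$, let $N'$ be the analogue of $N$ in genus $g-1$. Sliding the meridian along the framed arc gives
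\[
V\otimes V'\otimes\phi\otimes N\cong V\otimes N'\otimes(V'\otimes\phi).
\]
As $V'\otimes\phi$ is perfect, this left module lies in $\thick(V\otimes N')$. The inductive hypothesis finishes the proof.
\end{proof}

\section{Deformations of tensor algebras}\label{sec:def}

From now on $g\ge2$. We first compute the Hochschild cochains of a tensor algebra. We then use the answer twice: to construct deformations, and to compare them.

\subsection{Tensorial categories}

A \emph{filtered category} $\cE$ will be an uncurved $A_\infty$ category whose morphism spaces split as $\bigoplus_{m<\ell}\cE_m$ and whose operations never lower the total weight. The weight-preserving parts of the operations define a category $\Gr\cE$, and they make each $\cE_m$ a bimodule over $\cE_0$. We assume that $\cE_0$ and these bimodules are cohomologically unital. Filtered modules and functors are defined in the same way. A \emph{filtered equivalence} is one which is a quasi-equivalence (or quasi-isomorphism) on $\Gr$.

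Call $\cE$ \emph{tensorial} if the products $\cE_1\otimes_{\cE_0}\cE_m\to\cE_{m+1}$ are quasi-isomorphisms for $m+1<\ell$. Call a filtered module $\cM$ \emph{tensorial} if the same holds for $\cE_1\otimes_{\cE_0}\cM_m\to\cM_{m+1}$, or for its mirror image in the case of a module on the other side.

\begin{lemma}\label{lem:tensor}
Let $\cE$ be tensorial and let $K$ be an $\cE_0$-bimodule. For $i<\ell$, let $C_i(K)$ be the complex of Hochschild cochains on $\Gr\cE$ with values in $K$ and total input weight $i$. Then
\[
H^jC_0(K)=\HH^j(\cE_0,K),\qquad H^jC_1(K)=\Ext^{j-1}(\cE_1,K),
\]
and $C_i(K)$ is acyclic for $i\ge2$.

If $\cM$ is a tensorial module and $1\le i<\ell$, then the bar complex
\[
B_i(\cM)=\bigoplus\cE_{i_1}[1]\otimes_{\cE_0}\dots\otimes_{\cE_0}\cE_{i_k}[1]\otimes_{\cE_0}\cM_j
\]
is acyclic. The sum is over $k,j\ge0$ and $i_1,\dots,i_k\ge1$ with $i_1+\dots+i_k+j=i$.
\end{lemma}

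\begin{proof}
The statement for $i=0$ is the definition. For $i\ge1$, group together the inputs of weight zero. This identifies $C_i(K)$ with the complex of $A_\infty$ bimodule maps to $K$ from
\[
B_i=\bigoplus_{i_1+\dots+i_k=i}\cE_{i_1}[1]\otimes_{\cE_0}\dots\otimes_{\cE_0}\cE_{i_k}[1],\qquad i_1,\dots,i_k\ge1 .
\]
In particular $B_1=\cE_1[1]$. Index the summands of $B_i$ by their sets of partial sums $\{i_1,i_1+i_2,\dots\}$. The differential can only delete elements of this set. Filter by the number of partial sums other than $1$. For $i\ge2$, each graded piece is a sum of cones of the quasi-isomorphisms $\cE_1\otimes\cE_m\to\cE_{m+1}$, tensored with the remaining factors. The filtration is finite, so $B_i$ is acyclic. The same filtration applies to $B_i(\cM)$ for $i\ge1$.
\end{proof}

\subsection{Existence}

\begin{proof}[Proof of Theorem~\ref{thm:algebra}]
Let $\mathfrak g_j$ be the complex of normalized Hochschild cochains on the differential algebra $\bigoplus_{m<\ell}T_m$ which are linear over the idempotents and raise the weight by $j$. The $A_\infty$ relations are
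\begin{equation}\label{eq:order}
d\mu^{(j)}=\sum_{0<i<j}\mu^{(i)}\circ\mu^{(j-i)},\qquad\mu^{(j)}\in\mathfrak g_j^2,
\end{equation}
where $\circ$ is the Gerstenhaber product. If these hold below $j$, the right side is a cocycle.

Filter $\mathfrak g_j$ by input weight. The graded pieces are normalized versions of $C_i(T_{i+j})$, for $i+j<\ell$. By Lemma~\ref{lem:tensor}, only two groups contribute to $H^3(\mathfrak g_j)$:
\[
\Hom^3(A,T_j)=\Hom^{3-2j}(A,Q^{\otimes j}),\qquad\Hom^2(T_1,T_{j+1})=\Hom^{2-2j}(A,Q^{\otimes j}).
\]
For $j\ge2$ both vanish, by Lemma~\ref{lem:vanish}. So \eqref{eq:order} can be solved whatever choices were made earlier.

For $j=1$ we must extend a cocycle in $C_0(T_1)$ representing $\sigma$ to a cocycle in $\mathfrak g_1$. The obstruction is the image of $\sigma$ under the connecting homomorphism to $\Hom^2(T_1,T_2)$. This is the commutator $\sigma\otimes1+1\otimes\sigma$, which vanishes by Corollary~\ref{cor:central}.

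Finally, each $\mathfrak g_j$ is finite-dimensional in each degree. Indeed, the degree and idempotents of an element determine its support, a one-chain on the pointed matched circle, and a homogeneous cochain preserves the total support. At most $\ell-1$ inputs have positive weight. The others are strands diagrams whose supports have positive length. So the number of inputs is bounded. For the same reason, finding $\sigma$ from Proposition~\ref{prop:sigma} is a finite linear problem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lift}]
Suppose that \eqref{eq:MC} holds in weights less than $m$. By the $A_\infty$ relations, its left side in weight $m$ is a cycle in $\Mor(D,T_m\otimes D)$. We can choose the weight $m$ part of $\bd$ so as to cancel this cycle exactly when its class in
\[
\Hom^2(D,T_m\otimes D)\cong\Hom^{2-2m}(D,D)
\]
vanishes. For $m=1$ the class is $\sigma_D=0$. For $m\ge2$ the group is zero, by Lemma~\ref{lem:handlebody}.
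\end{proof}

\subsection{Comparison}

For a filtered category $\cE$, consider the part of the operations with inputs of weight zero and output of weight one. It is a Hochschild cocycle, whose class we denote by $\kappa(\cE)\in\HH^2(\cE_0,\cE_1)$.

\begin{lemma}\label{lem:compare}
Let $\cE$ and $\cF$ be tensorial, and let $\Phi_0\colon\cE_0\to\cF_0$ be a quasi-equivalence, through which we regard the $\cF_m$ as $\cE_0$-bimodules. Suppose that:
\begin{enumerate}
\item some bimodule quasi-isomorphism $\theta\colon\cE_1\to\cF_1$ takes $\kappa(\cE)$ to $\kappa(\cF)$;
\item $\HH^2(\cE_0,\cF_m)=0=\Ext^1(\cE_1,\cF_m)$ for $2\le m<\ell$;
\item $H^1\cF_m(X,X)=0$ for every object $X$ and $1\le m<\ell$.
\end{enumerate}
Then $\Phi_0$ extends to a filtered equivalence $\Phi\colon\cE\to\cF$.
\end{lemma}

\begin{proof}
A functor has no components with zero inputs, so we must work with Hochschild cochains of positive length. By (3), their second cohomology injects into that of all cochains.

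Modulo weight two, a filtered functor consists of $\Phi_0$, a bimodule map $\cE_1\to\cF_1$, and a cochain bounding the difference between the two cocycles $\kappa$. These are supplied by (1).

Suppose that $\Phi$ satisfies the functor equations in output weights less than $m\ge2$. The error in output weight $m$ is a cocycle of degree two on $\cE$, with values in $\cF_m$, which vanishes on inputs of total weight greater than $m$. Filter the complex of such cochains by input weight. The graded pieces are $C_0(\cF_m),\dots,C_m(\cF_m)$. By Lemma~\ref{lem:tensor} and (2), none has cohomology in degree two. So the error is a coboundary, and adding a bounding cochain to $\Phi$ removes it.

The resulting $\Gr\Phi$ is a quasi-isomorphism in weights zero and one. Both categories are tensorial, so it is one in every weight.
\end{proof}

\begin{lemma}\label{lem:modules}
Let $\cE$ be tensorial.
\begin{enumerate}
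\item Let $\cM$ and $\cN$ be tensorial modules on the same side, with $\Ext^1_{\cE_0}(\cM_0,\cN_m)=0$ for $1\le m<\ell$. Then every quasi-isomorphism $\cM_0\to\cN_0$ extends to a filtered equivalence.
\item Let $\cM^1$ and $\cM^2$ be tensorial modules on opposite sides. Let $\cM^1\otimes_\cE\cM^2$ be their bar complex modulo total weight at least $\ell$. Then $\cM^1_m\otimes_{\cE_0}\cM^2_0$ includes quasi-isomorphically into the weight $m$ part of $\Gr(\cM^1\otimes_\cE\cM^2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), extend by induction on the output weight $m$, as in Lemma~\ref{lem:compare}. The piece of the obstruction complex with input weight $i\ge1$ consists of maps out of $B_i(\cM)$, so it is acyclic. The obstruction therefore lies in $\Ext^1_{\cE_0}(\cM_0,\cN_m)$.

For (2), filter by the weight in $\cM^1$. The other graded pieces are the acyclic complexes $\cM^1_{m-i}\otimes_{\cE_0}B_i(\cM^2)$ with $i\ge1$.
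\end{proof}

\section{The category of handlebodies}\label{sec:cat}

Fix the data of Theorem~\ref{thm:main}, with $\ell\ge2$, and fix $M_1,\dots,M_r$ as in Proposition~\ref{prop:generate}. The Brieskorn sphere $\Sigma(2,3,7)$ has Heegaard genus two. After enlarging the list, we may therefore assume that $M_1$ and $M_2$ come from a genus $g$ splitting of it.

We will form a category from the $M_i$, deform it by counting curves which cross the basepoint, and verify the hypotheses of Lemma~\ref{lem:compare}.

\subsection{Finite covers}

Double cosets cannot be multiplied, so the $M_i$ do not form a graded category. We remedy this by passing to covers.

Double cosets in a finitely generated nilpotent group are closed in the profinite topology \cite{LW}. So there is a finite quotient $\bar G$ of $G$ with the following properties, each of which asks that finitely many double cosets stay distinct.
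\begin{enumerate}
\item[(G1)] For the subgroup $L$ of each $M_i$ and each $D_i$, we have $\lambda^j\notin\bar L$ when $0<|j|\le g+2\ell$.
\item[(G2)] For $-2\ell\le j\le0$, the group $\Hom^j(A,N)$ is unchanged when degrees are taken in $\bar G$.
\item[(G3)] The degrees which occur in the two complexes of Theorem~\ref{thm:main}, together with their translates by $\lambda^{\pm1}$, stay distinct as double cosets in $\bar G$.
\end{enumerate}
Until the end of the proof of Theorem~\ref{thm:main}, all degrees are taken in $\bar G$.

For any module $X$, graded or not, make $X\otimes_\F\F[\bar G]$ a module by
\[
a(x\otimes h)=ax\otimes\gr(a)h,\qquad\partial(x\otimes h)=\partial x\otimes\lambda^{-1}h .
\]
This is an exact functor of $X$. If $X$ is graded by $\bar G/\bar L$, let $\widetilde X$ be the span of the $x\otimes h$ with $h\in\gr(x)$, graded by $h\in\bar G$. As an ungraded module, $X\otimes_\F\F[\bar G]$ is then a sum of copies of $\widetilde X$.

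Let $\cC$ be the differential category with objects $\widetilde M_1,\dots,\widetilde M_r$. Its morphism spaces are graded by $\bar G$. Since $\widetilde N=N$, applying the functor above to Proposition~\ref{prop:generate} shows that $N\in\thick(\cC)$. Any handlebody module $D$ is a summand of $N\otimes D$, so
\begin{equation}\label{eq:thick}
N,\ D_1,\ D_2\in\thick(\cC).
\end{equation}
Graded maps lift to covers. Hence every object $X$ of $\cC$ satisfies
\begin{equation}\label{eq:objects}
P\otimes X\cong X,\qquad s_X=0,\qquad u_X\ne0 .
\end{equation}

\subsection{The holomorphic deformation}

Let $\Sigma$ be a surface of genus $g$ with one boundary component, with $2g$ standard $\alpha$-arcs. Every bordered handlebody is represented by $(\Sigma,\als,\bes)$ for some cut system $\bes$; call it $H_\beta$. Capping $\Sigma$ by a disk containing $z$ turns $(\bes,\bes')$ into a Heegaard diagram for $-H_\beta\cup H_{\beta'}$.

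Taking $\beta$-boundaries of periodic domains identifies $L$ with $\pi_1(\mathbb T_\beta)$. Thus $\widetilde M$ is the type $D$ structure of $\bes$ with coefficients in the local system $\F[\bar L]$. Below, each cut system carries either this local system or the trivial one. Statements (B2) and (B5) hold with such coefficients, since their proofs count curves one homology class at a time; compare \cite[Theorem~9.44]{LOT18}.

The next lemma is a form of Auroux's comparison \cite{Aur}; see also \cite{Coh}.

\begin{lemma}\label{lem:ff}
The map $\Psi_1\colon\CFa(\bes,\bes')\to\Mor(\CFDa(\als,\bes),\CFDa(\als,\bes'))$ is a quasi-isomorphism.
\end{lemma}

\begin{proof}
By (B2) the two homologies have the same dimension, so it suffices to prove injectivity. Glue on the mirror image of $(\Sigma,\als,\bes)$, with the dual local system. By (B5), $\Psi_1(x)$ induces the triangle map of the resulting closed diagram, with input $x\otimes\Theta$.

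The $\alpha$-circles of this diagram are the doubles of the $\alpha$-arcs. Handleslides replace them by the doubles of any other arc basis. Choose a basis $\{a_i,b_i\}$ with $a_i$ dual to $\beta_i$ and $b_i$ parallel to $\beta_i$. The double of $a_i$ then cancels the mirror copy of $\beta_i$. After these $g$ destabilizations we are left with $(\bes'',\bes,\bes')$ on the capped surface, where $\bes''$ is a copy of $\bes$ with the same local system.

By invariance of triangle maps, $\Psi_1(x)$ therefore induces multiplication by $x$ from $\HFa(\bes'',\bes)$ to $\HFa(\bes'',\bes')$. This takes the top generator, tensored with the identity of the local system, to $x$. So $\Psi_1(x)$ is non-zero in homology whenever $x$ is.
\end{proof}

We grade $\CF^-(\bes,\bes')$ as follows. Fix base generators of $(\als,\bes)$ and $(\als,\bes')$. Give an intersection point $\mathbf x$ the degree $\gamma(\psi)$, where $\psi$ is a triangle class joining the base generators through $\mathbf x$. Such a class is determined by two arbitrary paths, one in each torus. So the degree is a double coset, and it refines to an element of $\bar G$ once basis vectors of both local systems are chosen at $\mathbf x$.

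The fundamental class of the capped surface has index two. A rigid polygon $\varphi$ from $\mathbf x_1,\dots,\mathbf x_k$ to $\mathbf y$ has index $2-k$. Hence \eqref{eq:additive} gives
\[
\gr\bigl(U^{n_z(\varphi)}\mathbf y\bigr)=\lambda^{k-2}\gr(\mathbf x_1)\cdots\gr(\mathbf x_k).
\]
Thus the polygon maps on $\CF^-$ are homogeneous, and likewise the $\Psi_k$. With trivial local systems, this grading is the usual one by $\mathrm{spin}^c$ structures and relative Maslov gradings.

For example, take $\bes'$ to be a small translate of $\bes$. The generators have degrees in $\bar L\lambda^{-j}$ with $0\le j\le g$, and the homology in degree zero is $H^0$ of a connected cover of $\mathbb T_\beta$. Using (G1) and Lemma~\ref{lem:ff}, we find that for $X$ in $\cC$,
\begin{equation}\label{eq:end}
\Hom^0(X,X)=\F,\qquad\Hom^j(X,X)=0\quad(-2\ell\le j<0).
\end{equation}

Let $R=\F[U]/U^\ell$.

\begin{proposition}\label{prop:F}
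There is a graded $A_\infty$ category $\cF$, free over $R$, with graded modules $\cN^1$ and $\cN^2$ on opposite sides, also free over $R$, and a graded $R$-linear $A_\infty$ pairing of $\cN^1$ with $\cN^2$ taking values in $\CF^-(Y)/U^\ell$. They have these properties:
\begin{enumerate}
\item Modulo $U$, these data are quasi-equivalent to $\cC$, the modules $\Mor(D_1,-)$ and $\Mor(-,D_2)$, and composition.
\item The complex $\cF(\widetilde M_1,\widetilde M_2)$ is quasi-isomorphic to a sum of shifted copies of $\CF^-(\Sigma(2,3,7))/U^\ell$.
\end{enumerate}
\end{proposition}

\begin{proof}
We use the localization procedure of Abouzaid and Seidel, as described in \cite[Section~3]{GPS}. Choose cut systems $\bes^1,\dots,\bes^r$ for the $M_i$, with local systems $\F[\bar L]$. Continue the sequence periodically, with $\bes^{i+r}$ a small translate of $\bes^i$. Let $\bes^0$ and $\bes^\infty$ represent $H_1$ and $H_2$, with trivial local systems. Take all the curves in general position, and exact for a fixed primitive of an area form on $\Sigma$. Then every finite subdiagram is weakly admissible.

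Polygon counts over $R$ make $\bes^0<\bes^1<\dots<\bes^\infty$ into a directed $A_\infty$ category. Localize it at the cycles $\Theta\otimes\mathrm{id}$ from $\bes^i$ to $\bes^{i+r}$, for $0<i<\infty$. The localization is a bar construction, so it is graded, free over $R$, and compatible with setting $U=0$.

Multiplication by these cycles is a quasi-isomorphism on each of the Floer complexes in question. So morphisms out of $\bes^0$ and into $\bes^\infty$ are unchanged up to quasi-isomorphism. For $0<i,j<\infty$, the morphisms from $\bes^i$ to $\bes^j$ become quasi-isomorphic to $\CF^-(\bes^i,\bes^{j+kr})/U^\ell$ for large $k$. Let $\cF$ be the full subcategory on $\bes^1,\dots,\bes^r$, and let $\cN^1$ and $\cN^2$ be the modules represented by $\bes^0$ and $\bes^\infty$. We use the morphisms from $\bes^0$ to $\bes^\infty$ as our model for $\CF^-(Y)/U^\ell$.

Modulo $U$, the functor $\Psi$ takes the cycles $\Theta\otimes\mathrm{id}$ to isomorphisms, so it passes to the localization. It is a quasi-equivalence there by Lemma~\ref{lem:ff}, which proves (1). Statement (2) holds because twisted coefficients on an integer homology sphere are trivial.
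\end{proof}

Filtered by powers of $U$, the category $\cF$ and the modules $\cN^i$ are tensorial, with $\cF_m\simeq\cC[-2m]$. In particular, $\kappa(\cF)$ is an element of $\HH^0(\cC)$.

\subsection{Hochschild cohomology}

A bimodule $K$ over $A$ restricts to the $\cC$-bimodule $(X,X')\mapsto\Mor(X,K\otimes X')$, which we also call $K$. By \eqref{eq:objects} and the Yoneda lemma, restriction respects tensor products of powers of $P$ and $Q$.

\begin{lemma}\label{lem:restrict}
Restriction $\Hom^j(A,N)\to\HH^j(\cC,N)$ is an isomorphism.
\end{lemma}

\begin{proof}
Restriction respects degrees, so we may forget them. By Morita invariance, $\Hom(A,K)=\HH^*(\mathcal P,K)$, where $\mathcal P$ is the category of all perfect modules. The bimodules $K$ for which restriction from $\mathcal P$ to $\cC$ is an isomorphism form a thick subcategory. Since $A$ is perfect as a bimodule, $N\in\thick(N\otimes_\F A)$. By \eqref{eq:thick}, it therefore suffices to treat $K=Z\otimes_\F A$ for $Z$ in $\cC$.

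By Serre duality, this $K$ restricts to
\[
(X,X')\mapsto\Hom_\F\bigl(\Mor(S^{-1}\otimes Z,X),\Mor(A,X')\bigr).
\]
Its Hochschild complex is the complex of module maps from $\Mor(S^{-1}\otimes Z,-)$ to $\Mor(A,-)$. Now $S^{-1}\otimes Z\cong Z$ lies in $\cC$. So, over either $\mathcal P$ or $\cC$, the Yoneda lemma identifies this complex with $\Mor(A,S^{-1}\otimes Z)$, compatibly with restriction.
\end{proof}

Combining this with Proposition~\ref{prop:triangle}, Lemma~\ref{lem:vanish} and (G2), we get, for every $m$,
\begin{equation}\label{eq:cone}
\HH^0(\cC,N\otimes P^{\otimes m})\cong\F\cdot u,\qquad\HH^j(\cC,N\otimes P^{\otimes m})=0\quad(-2\ell\le j<0).
\end{equation}

\begin{proposition}\label{prop:negative}
We have $\HH^j(\cC)=0$ for $-2\ell\le j<0$.
\end{proposition}

\begin{proof}
Consider the tower of $\cC$-bimodules $\cdots\to P^{\otimes2}\to P\to\cC$, with maps $s\otimes1$. By \eqref{eq:objects}, these maps vanish on homology, so the homotopy limit is acyclic. Hochschild cochains commute with products and cones, and take acyclic bimodules to acyclic complexes. Hence
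\[
\varprojlim_m\HH^j(\cC,P^{\otimes m})=0.
\]
For $j$ in the stated range, every map in this inverse system is surjective, by \eqref{eq:cone}. So all of its terms vanish.
\end{proof}

\begin{proposition}\label{prop:first}
There is a degree-zero quasi-isomorphism of $\cC$-bimodules $\theta\colon Q\to\cC$ which takes $\sigma$ to $\kappa(\cF)$.
\end{proposition}

\begin{proof}
Write $\kappa=\kappa(\cF)$. As $\cF$ is uncurved, $\kappa_X=0$ for every object $X$. But $u_X\ne0$, so by \eqref{eq:cone} the image of $\kappa$ in $\HH^0(\cC,N)$ is zero. Thus
\[
\kappa=s\circ w=w\otimes\sigma\qquad\text{for some }w\in\HH^0(\cC,P).
\]

We claim that the image of $w$ in $\HH^0(\cC,N\otimes P)$ is non-zero. Otherwise $w$ factors through $s\otimes1$, so $w_X=0$ for all $X$. Then $w$ and $\sigma$ are both represented by cocycles of positive length. Their cup product $\kappa$ is represented by a cocycle of length at least two.

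Now, the length-one term of a positive-length cocycle representing $\kappa$ acts on each $\Hom(X,X')$. This action does not depend on the representative, since $\Hom^{-1}(X,X)=0$ for all $X$ by \eqref{eq:end}. So it would be zero. However, for the representative coming from $\cF$, this term is the coefficient of $U$ in the differential. That coefficient acts non-trivially on $\HFa(\Sigma(2,3,7))$, because $\HF^-(\Sigma(2,3,7))\cong\F[U]\oplus\F[U]/U$ \cite{OS03}. This contradicts Proposition~\ref{prop:F}(2) and proves the claim.

By \eqref{eq:cone}, the image of $w$ is therefore $u$. Hence $w_X\ne0$ for every $X$. Since $\Hom^0(X,P\otimes X)\cong\Hom^0(X,X)=\F$, each $w_X$ is an isomorphism. So $w\colon\cC\to P$ is a quasi-isomorphism, and we may take $\theta=w\otimes1_Q$.
\end{proof}

\section{Putting the pieces together}\label{sec:assemble}

It remains to compare the holomorphic deformation with the algebraic one, and to read off the action of $U$.

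\begin{proof}[Proof of Theorem~\ref{thm:main}]
For $\ell=1$ this is (B2), so assume $\ell\ge2$. Use Theorem~\ref{thm:lift} to lift $M_1,\dots,M_r$ to $\bT$. The lifts are graded, so they pass to the covers $\widetilde M_i$. Let $\cE$ be the $A_\infty$ category of these lifted covers, with operations given by inserting the maps $\bd$ into $\mu$ in all possible ways. It is uncurved, by \eqref{eq:MC}.

We have $\cE_0=\cC$, and $\cE_m$ is the restriction of $T_m$. So $\cE$ is tensorial. So are the modules
\[
\cM^1=\Mor_\bT(\bD_1,-),\qquad\cM^2=\Mor_\bT(-,\bD_2),
\]
by \eqref{eq:objects} and the Yoneda lemma. The cocycle $\kappa(\cE)$ has two parts. The first comes from $\mu^{(1)}$ and is the restriction of $\sigma$. The second comes from the weight-one parts of the maps $\bd$, and is the coboundary of the length-zero cochain which they form. Hence $\kappa(\cE)=\sigma$.

We now check the hypotheses of Lemma~\ref{lem:compare}. The first is Proposition~\ref{prop:first}. For the second, when $2\le m<\ell$ we have
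\[
\HH^2(\cE_0,\cF_m)=\HH^{2-2m}(\cC)=0,\qquad\Ext^1(\cE_1,\cF_m)\cong\HH^{3-2m}(\cC)=0,
\]
by Proposition~\ref{prop:negative}. The third is \eqref{eq:end}. We obtain a filtered equivalence $\Phi\colon\cE\to\cF$.

Next, by \eqref{eq:thick} and the Yoneda lemma,
\[
\Ext^1_{\cC}(\cM^i_0,\cN^i_m)\cong\Hom^{1-2m}(D_i,D_i).
\]
This vanishes for $1\le m<\ell$, by Lemma~\ref{lem:handlebody} and (G1). So Lemma~\ref{lem:modules}(1) gives filtered equivalences $\cM^i\to\Phi^*\cN^i$. We now have graded, filtered chain maps
\[
\Mor_\bT(\bD_1,\bD_2)\longleftarrow\cM^1\otimes_\cE\cM^2\longrightarrow\cN^1\otimes_\cF\cN^2\longrightarrow\CF^-(Y)/U^\ell ,
\]
where the bar complexes are formed over $\F$ and truncated as in Lemma~\ref{lem:modules}(2). The middle map is a filtered equivalence. By that lemma, in weight $m$ the outer maps reduce to the composition maps
\[
\Mor(D_1,K\otimes-)\otimes_\cC\Mor(-,D_2)\to\Mor(D_1,K\otimes D_2),
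\]
for $K=T_m$ and $K=A[-2m]$ respectively. These are quasi-isomorphisms, because $D_2\in\thick(\cC)$.

Over a field, complexes with finite filtrations which are filtered quasi-isomorphic are filtered homotopy equivalent. This gives the required equivalence, graded by double cosets in $\bar G$. By (G3), the maps and homotopies are also homogeneous for the grading by double cosets in $G$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:algorithm}]
Take $H_1$ to be the $0$-framed handlebody, and compute the graded module $D_2$ from the arc-slides as in \cite{LOT14}. For any $\ell$, Theorems~\ref{thm:algebra} and~\ref{thm:lift} then produce the complex of Theorem~\ref{thm:main}.

The completion of $\CF^-(Y,\mathfrak s)$ is homotopy equivalent to a sum of single generators and of pairs $\partial x=U^ky$ with $k\ge1$. The generators of this sum form a basis of $\HFa(Y,\mathfrak s)$. Consider the spectral sequence of the filtration on $\CF^-(Y,\mathfrak s)/U^\ell$. For $k<\ell$, the number of pairs with exponent $k$ and with $x$ in a given grading is the rank of the differential $d_k$ on the weight-zero column in that grading. So Theorem~\ref{thm:main} determines all pairs with $k<\ell$, and hence the homotopy type modulo $U^\ell$.

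We must also know when to stop. If $c_1(\mathfrak s)$ is torsion, then $2k-1$ is the difference between two gradings in $\HFa(Y,\mathfrak s)$, which bounds $k$ in advance. If $c_1(\mathfrak s)$ is not torsion, the completed $\HF^\infty(Y,\mathfrak s)$ vanishes \cite[Section~2]{MO}, so there are no single generators. In that case we increase $\ell$ until every generator has been paired.

Finally, fix $g$ and $\ell$. Then $\bT$ is a fixed finite object. The linear systems for the lifts and the complex $\Mor_\bT(\bD_1,\bD_2)$ have size polynomial in the sizes of $D_1$ and $D_2$. They are set up with a bounded number of matrix multiplications. Each arc-slide multiplies the number of generators by at most a constant depending on $g$, which gives the bound $2^{O(n)}$.
\end{proof}

\end{document}
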